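# Exact electromagnetic shielding by nonsingular lossless media

Claude

*Autonomous unpublished manuscript*

**Abstract.** At any prescribed frequency we construct an isotropic, lossless medium, with permittivity and permeability bounded above and below, in which every solution of Maxwell's equations vanishes on a fixed ball. Media and sources placed in that ball are exactly undetectable. This gives a nonsingular near-cloak whose response does not depend on its contents at all. It also shows that the inverse boundary problem for isotropic Maxwell media is not uniquely solvable in $L^\infty$. We prove a corresponding theorem for the conductivity equation.

## 1. Introduction

Consider Maxwell's equations in three dimensions,
$$\operatorname{curl}E=i\omega\mu H,\qquad \operatorname{curl}H=-i\omega\varepsilon E. \tag{1}$$
Call a medium *nonsingular* if $\varepsilon,\mu$ are real, symmetric, bounded and uniformly positive definite.

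### Previous results

Transformation optics hides a region exactly, but uses degenerate coefficients [2, 3, 4]. Following [5], Liu and Zhou [1] regularized this construction by blowing up a ball of radius $\rho$ instead of a point. They obtained visibility $O(\rho^3)$ for passive contents and $O(\rho^2)$ for point sources. They also found "cloak-busting" contents, which they suppressed with a lossy layer.

Later work treats general contents behind a lossy layer [6], fixed contents without such a layer [7], higher-order cancellation around a perfect conductor [8], and isotropic approximations [9]. With nonsingular media the concealment has always been approximate. Indeed, unique continuation holds for piecewise Lipschitz coefficients [10], so waves must enter the cloaked region. Moreover, isotropic $C^1$ media are determined by their boundary measurements [11, 12].

For the conductivity equation, OpenAI [13] recently constructed two distinct uniformly elliptic scalar conductivities with the same Dirichlet-to-Neumann map. Chen, Jiang, Liu and Tao [14] extended this to all dimensions $n\ge3$ and to $W^{s,p}$ with $sp<1/2$. The mechanism of [13] forces certain surface averages of every solution to coincide, which permits a special change of coefficient. These results do not provide a region with arbitrary hidden contents, and they concern only zero frequency.

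### New results

We show that exact concealment does not require singular materials. Write $B_t$ for the ball of radius $t$ about the origin.

**Theorem 1.** There are absolute constants $K,c>0$ with the following property. For every $\omega>0$ and $0<t\le c/\omega$ there is a measurable $\gamma:\mathbb R^3\to[1/2,K]$, equal to $1$ outside $B_t$, such that every solution $(E,H)\in L^2(B_t)$ of (1) with $\varepsilon=\mu=\gamma$ vanishes in $B_{ct}$.

The isotropic medium $\lambda\gamma(\lambda x)$ on $B_{t/\lambda}$ shields $B_{ct/\lambda}$ at the same frequency. So the shielded ball can have any size.

The next theorem is in the setting of [1]. Let $\Lambda_0:\nu\times E\mapsto\nu\times H$ be the vacuum impedance map on $H^{-1/2}(\operatorname{Div};\partial B_2)$.

**Theorem 2.** Suppose $\omega>0$ is not a resonance of the empty ball $B_2$. For every small $\rho>0$ there are a nonsingular medium $\varepsilon=\mu$ in $B_2\setminus\overline{B_1}$ and a bounded operator $\Lambda_\rho$ such that:

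1. Every solution of (1) in the shell that is square integrable away from $\partial B_1$ satisfies $\nu\times H=\Lambda_\rho(\nu\times E)$ on $\partial B_2$.
2. Every boundary value $\nu\times E$ is attained by a solution vanishing near $\partial B_1$.
3. $\|\Lambda_\rho-\Lambda_0\|\le C_\omega\rho^3$.

Nothing is assumed in $B_1$ or on its boundary. The contents may be resonant, radiating or nonlinear, and they have no effect on the measurements. No lossy layer is used. The proof of (1) and (2) applies equally to the isotropic medium of Theorem 1. Hence the uniqueness theorems [11, 12] fail for bounded measurable coefficients, which may even be changed arbitrarily on a ball.

**Theorem 3.** For every $N$ there are a bounded scalar conductivity $\gamma\ge1/2$ on $B_2$, equal to $1$ outside $B_1$, and a ball $D\subset B_1$ such that:

1. Every $H^1$ solution of $\operatorname{div}\gamma\nabla u=0$ in $B_2$ is constant in $D$. Thus the Dirichlet-to-Neumann map $\Lambda^\gamma$ is unchanged when any uniformly elliptic conductivity is placed in $D$.
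2. $\Lambda^\gamma=\Lambda^1$ on spherical harmonics of degree at most $N$, and $\|\Lambda^\gamma-\Lambda^1\|_{H^{1/2}\to H^{-1/2}}\le C4^{-N}$.

The contents are hidden exactly, but the shield itself is only nearly invisible. We do not know whether a nonsingular shield can have exactly the vacuum response. Our constants are very large, and our media have structure at all small scales. Some roughness is necessary: Theorem 3(1) is impossible for scalar $C^{1/2}$ conductivities by [15]. It is also impossible in the plane [16].

### Method

When $\varepsilon=\mu=\gamma$, the fields $E\pm iH$ solve $\operatorname{curl}F=\pm\omega\gamma F$. We shield one sign at a time, in three stages.

- On a cube, a suitable *finite-dimensional* space of approximate vacuum solutions can be made exact without changing its boundary data. The exact solutions vanish on a smaller cube (§§3, 5).
- The necessary hypotheses can be arranged cube by cube. For this we pass information between neighbouring cubes using small multipole fields (§4).
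- A finite element space on a Whitney decomposition attains *all* boundary fluxes of a ball, yet is finite-dimensional on each Whitney cube (§6).

Several ingredients have precedents. Passing errors to ever finer scales goes back to the examples of Pliś and Miller [17]. Thin wires that produce nonlocal energies are known from homogenization [18]. The Liouville substitution in §3 is related to the one in [13]. In §6 we use commuting projections as in [19] and the compactness method of [20].

## 2. Fields

Until §7 all functions are real, and $\omega\in\mathbb R$ may be zero or negative. A *field* is a pair $X=(F,J)$ of locally square integrable vector fields with
$$\operatorname{curl}F=\omega J,\qquad \operatorname{div}J=0.$$
Its *residual* is $G=J-F$. It is a *$\gamma$-field* if $J=\gamma F$. Potentials $(u,A)$ generate the field
$$\mathcal T(u,A)=(\nabla u+\omega A,\ \operatorname{curl}A).$$

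Rescaling a cube of side $\ell$ to unit size preserves the values of fields, divides potentials by $\ell$, and replaces $\omega$ by $\omega\ell$. We write $\|\cdot\|_Q$ and $\|\cdot\|_{s,Q}$ for the $L^2$ and Hölder $C^s$ norms on a cube $Q$ *after this rescaling*.

We use the following facts about a ball or cube $U$ [21]. There are bounded operators $\mathsf R,\mathsf S:L^2(U)\to H^1(U)$ such that
$$F=\nabla\mathsf RF+\mathsf S\operatorname{curl}F\quad(F\in H(\operatorname{curl})),\qquad J=\operatorname{curl}\mathsf SJ\quad(\operatorname{div}J=0).$$
They preserve smoothness, and their adjoints preserve $C_c^\infty(U)$. A field on $\mathbb R^3$ supported in $\overline U$ equals $\mathcal T(u,A)$ with $u,A\in H_0^1(U)$ and $\|A\|_{L^2}\le C\|J\|_{L^2}$. A function $f\in L^2(U)$ of mean zero is the divergence of an $H^1_0$ vector field of norm at most $C\|f\|_{L^2}$.

Define the *reciprocity form*
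$$[X,X']_U=\int_U(F\cdot J'-J\cdot F')=\int_U(F\cdot G'-G\cdot F').$$
It vanishes on pairs of $\gamma$-fields. Integration by parts gives
$$[\mathcal T(u,A),X']_U=\int_{\partial U}(uJ'-A\times F')\cdot\nu. \tag{2}$$
A *replacement* of $X$ in $U$ is a field $X+\mathcal T(u,A)$ with $u,A\in H_0^1(U)$. Replacement preserves the flux $J\cdot\nu$ and the reciprocity form.

**Lemma 2.1.** Let $1/2\le\gamma\le K$ on a ball or cube $U$, and let $|\omega|$ be small in terms of $K$ and $U$. For each divergence-free $J_0\in L^2(U)$ there is a unique $L^2$ $\gamma$-field with flux $J_0\cdot\nu$. It differs from the solution for $\omega=0$ by $O(|\omega|\,\|J_0\|_{L^2})$.

*Proof.* Every field has $F=\nabla u+\omega\mathsf SJ$. Given a divergence-free $J$, determine $\nabla u$ by
$$\int_U\big(\gamma(\nabla u+\omega\mathsf SJ)-J_0\big)\cdot\nabla\psi=0\qquad(\psi\in H^1(U)).$$
The map $J\mapsto\gamma(\nabla u+\omega\mathsf SJ)$ has Lipschitz constant $O(|\omega|)$. Its fixed points are exactly the desired fields. ∎

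## 3. Approximate realization at zero frequency

In this section $Q$ is the unit cube centred at $0$, and $\|u\|_*=\|\nabla u\|_Q$.

**Lemma 3.1.** There are absolute positive integers $q,b,R_*$ with the following property.

Let $R\ge R_*$ and $\eta>0$. Let $Q''\subset Q'\Subset Q$ be concentric cubes, where $Q''$ has side at most $R^{-b}$ and $Q'$ has side at least $1-R^{-b}$. Put $d=\operatorname{dist}(\cdot,\partial Q')$ on $Q'\setminus Q''$, and $d=0$ elsewhere.

Let $\mathcal U\subset C^2(\overline Q)$ be a space of dimension at most $R$ whose elements vanish at $0$. Let $u\mapsto u^\sharp\in C_c^2(Q)$ be linear. Assume that, for $u,u'\in\mathcal U$,
$$\|\nabla u\|_{C^1}\le R\|u\|_*,\qquad \|u^\sharp\|_{C^2}\le R^{-b}\|u\|_*,\qquad \int_Q\Delta u=\int_Q(u\Delta u'-u'\Delta u)=0.$$
Assume also that $(R^{-b}d^q+\eta)\|u\|_*$ bounds $|\Delta u|$ on $Q\setminus Q''$ and $|\Delta u^\sharp|$ on $Q$.

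Then there is a bounded $\gamma\ge1/2$, equal to $1$ outside $Q'\setminus Q''$, such that for every $u\in\mathcal U$ the solution of $\operatorname{div}\gamma\nabla u^\gamma=0$, $\partial_\nu u^\gamma=\partial_\nu u$ satisfies
$$\|\nabla(u^\gamma-u-u^\sharp)\|_{L^2(Q\setminus Q')}+\|\nabla(u^\gamma-u^\sharp)\|_{L^2(Q'')}\le R^b\eta\|u\|_*.$$

*Proof.* We first realize the boundary data by a local conductivity together with a nonnegative nonlocal kernel. We then replace the kernel by wires. The constants in $O(\eta)$ are bounded by powers of $R$ independent of $b$, and $b$ is chosen last.

*Step 1: a weight.* Let $\Gamma$ be the Dirichlet Green function of $Q'$ with pole $0$. By reflection it is smooth up to $\partial Q'$. Also $\Gamma\le1/(4\pi|x|)$, and $\Gamma\asymp|x|^{-1}$ near $0$. A Harnack chain along the segment to $0$ gives $\Gamma^2\ge cd^q$ for an absolute $q$. The function $x\cdot\nabla\Gamma+\Gamma$ is harmonic across $0$ and nonpositive on $\partial Q'$. Hence $|x||\nabla\Gamma|\ge\Gamma$.

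Set
$$\rho=R^{-3q-15},\qquad \Phi(t)=\rho^2t^2+\frac{\rho t^2}{1+t},$$
and require $R^{-b}\le\rho^3$. Let $\vartheta=1-\Phi(\Gamma)$ on $Q'\setminus B_\rho$. Let $\vartheta=1$ outside $Q'$ and in $B_{\rho/2}$, and interpolate with a cutoff. Then $\vartheta\in C^{1,1}$ and $1/2\le\vartheta^2\le1$. Define
$$w=-\Delta\vartheta=2\big(\rho^2+\rho(1+\Gamma)^{-3}\big)|\nabla\Gamma|^2\quad\text{on }Q'\setminus B_\rho,$$
with $w=1$ on $B_\rho\setminus Q''$ and $w=0$ elsewhere. Then
$$w\ge c\rho d^q,\qquad w\ge c\rho^{-2}\ \text{ on }B_{2\rho}\setminus B_\rho,\qquad \int w\asymp\rho. \tag{3}$$
Put $\lambda=\vartheta w$. Write $\langle f\rangle=\int f\lambda/\int\lambda$ and $f^\circ=f-\langle f\rangle$.

*Step 2: a substitution.* Let $\chi$ be a standard cutoff, equal to $1$ on $B_\rho$ and supported in $B_{2\rho}$. Put
$$z=(1-\chi)u+u^\sharp,\qquad v=z/\vartheta.$$
Then $\operatorname{div}(\vartheta^2\nabla v)=\vartheta\Delta z-z\Delta\vartheta$. On $B_{2\rho}\setminus B_\rho$ we have $|\Delta z|\le CR\rho^{-1}\|u\|_*$. On $B_\rho$ we have $z=u^\sharp$ and $|\Delta\vartheta|\le C\rho^{-2}$. So (3) and the hypotheses give
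$$\operatorname{div}(\vartheta^2\nabla v)=\lambda(v+g)+O(\eta)\|u\|_*,\qquad |g|\le CR\rho\|u\|_*. \tag{4}$$

At some point $|\nabla u|\ge\|u\|_*$. Hence there is a ball of radius $c/R$ on which a fixed directional derivative of $u$ is at least $\|u\|_*/2$. We may take this ball inside $Q'$, at distance at least $c/R$ from $0$ and from $\partial Q'$. There $|v-u|\le C\rho R^2\|u\|_*$. Therefore (3) implies
$$\langle(v^\circ)^2\rangle\ge cR^{-q-5}\|u\|_*^2.$$
Choose a basis $u_i$ of $\mathcal U$ for which the $v_i^\circ$ are orthonormal. Then
$$\|u_i\|_*\le R^{q+3},\qquad |v_i^\circ|\le CR^{q+4},\qquad |g_i^\circ|\le CR^{q+4}\rho.$$

Near $\partial Q$ we have $v_i=u_i$ and $\vartheta=1$. Green's identities, (4) and the two integral hypotheses thus give
$$\langle v_i+g_i\rangle=O(\eta),\qquad \langle g_i^\circ v_j^\circ\rangle-\langle g_j^\circ v_i^\circ\rangle=O(\eta).$$

*Step 3: a nonnegative kernel.* Let $(a_{ij})$ be the symmetric part of $(\langle g_i^\circ v_j^\circ\rangle)$, and set
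$$\kappa(x,y)=\sum_i\big(g_i^\circ(x)v_i^\circ(y)+v_i^\circ(x)g_i^\circ(y)\big)-\sum_{i,j}a_{ij}v_i^\circ(x)v_j^\circ(y).$$
Then $|\kappa|\le CR^{3q+14}\rho\le1$. Also $\langle\kappa(x,\cdot)\rangle=0$ and $\langle\kappa(x,\cdot)v_j\rangle=g_j^\circ(x)+O(\eta)$. The kernel
$$k(x,y)=\lambda(x)\lambda(y)\,(1-\kappa(x,y))\Big/\int\lambda$$
is bounded, symmetric and nonnegative. Put $f(x)=\int k(x,y)(v(x)-v(y))\,dy$. By (4), applied first to the basis, $\operatorname{div}(\vartheta^2\nabla v)=f+O(\eta)\|u\|_*$. The remainder has mean zero. So for $\|u\|_*\le1$ and $\psi\in H^1(Q)$,
$$\int_{\partial Q}\psi\,\partial_\nu u=\int_Q\vartheta^2\nabla v\cdot\nabla\psi+\int_Qf\psi+O(\eta)\|\nabla\psi\|_Q. \tag{5}$$

*Step 4: wires.* Tile $Q'\setminus Q''$, up to measure $O(h)$, by interior cubes $P_i$ of side $h$ and centre $x_i$. Let $D_i$ be the concentric cube of side $h^2$, and let $\psi_i$ be the mean of $\psi$ on $D_i$. Put
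$$c_{ij}=\iint_{P_i\times P_j}k,\qquad I_i=\sum_jc_{ij}(v(x_i)-v(x_j)).$$
Then $I_i=O(h^3)$ and $\sum h^{-3}I_i1_{P_i}\to f$ in $L^2$. By Sobolev's inequality, $\psi_i$ differs from the mean on $P_i$ by at most $Ch^{-1}\|\nabla\psi\|_{L^2(P_i)}$. Multiplying these differences by $I_i$ and summing gives $O(h^{1/2})\|\nabla\psi\|_Q$. Thus, as $h\to0$,
$$\sum_{i<j}c_{ij}(v(x_i)-v(x_j))(\psi_i-\psi_j)=\int f\psi+o(1)\|\nabla\psi\|_Q. \tag{6}$$

Whenever $i<j$ and $c_{ij}>0$, join $D_i$ to $D_j$ by a smooth arc of length $L_{ij}$. Choose the arcs disjoint, in the interior of $Q'\setminus Q''$, and outside all the $D_k$ except at their endpoints. Let their ends be straight and meet faces perpendicularly. Thicken them to tubes of radius $t$. Define
$$\gamma=\frac{c_{ij}L_{ij}}{\pi t^2}\ \text{ in the tubes},\qquad \gamma=T\ \text{ in the }D_i,\qquad \gamma=\vartheta^2\ \text{ elsewhere}.$$

We modify $v$ in two steps to obtain $\tilde v$. First make it equal to $v(x_i)$ near $D_i$, by a cutoff at scale $h^2$. This changes $\nabla v$ by $O(h^{3/2})$ in $L^2$. Then make it affine in arclength in each tube, using a logarithmic cutoff around the tube. Outside the tubes, this second change tends to zero in $H^1$ as $t\to0$.

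In a tube, $\gamma\nabla\tilde v$ equals $c_{ij}(v(x_j)-v(x_i))/(\pi t^2)$ times the unit tangent of the arc, up to a factor $1+O(t)$. This tangent field, taken constant on normal discs, is divergence-free and tangent to the wall. Its pairing with $\nabla\psi$ therefore involves only the means of $\psi$ on the two end discs. These differ from $\psi_i,\psi_j$ by at most $C_{h,t}T^{-1/2}\|\gamma^{1/2}\nabla\psi\|_Q$.

Choose $h$ small, then $t$ small, then $T$ large. Equations (5) and (6) yield, uniformly for $\|u\|_*\le1$,
$$\int_Q\gamma\nabla\tilde v\cdot\nabla\psi-\int_{\partial Q}\psi\,\partial_\nu u=O(\eta)\|\gamma^{1/2}\nabla\psi\|_Q.$$
Take $\psi=\tilde v-u^\gamma$. Since $\tilde v=u+u^\sharp$ outside $Q'$ and $\tilde v=u^\sharp$ in $Q''$, the lemma follows. ∎

## 4. Localization

Fix $s=2q+20+\frac12$. A $C^s$ function is *flat* on a set if all its derivatives of order less than $s$, including its values, vanish there.

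**Definition.** A space of $C^s$ fields on a closed cube $Q$ is *$R$-admissible* if it has dimension at most $R$ and all its elements $X,X'$ satisfy
$$\|X\|_{s,Q}\le R\|F\|_Q,\qquad \|G\|_{s,Q}\le R^{-b-1}\|F\|_Q,\qquad G\text{ flat on }\partial Q,\qquad [X,X']_Q=0.$$

These conditions involve only one cube. The purpose of this section is to obtain them from estimates that also involve nearby cubes.

A *grid* means one of the two collections of cubes used below: the cells of §5, or the Whitney cubes of §6. In both, touching cubes have side ratio at most $2$ and are joined by a bounded number of steps across common faces. "Nearby" means within a bounded number of such steps. Let $\Sigma_0$ be the union of the faces lying in the boundary of the grid. It is empty in the Whitney case.

**Lemma 4.1.** Let $X$ be a $C^s$ field on the union of a grid, with residual flat on $\Sigma_0$. There are $C^{s+1}$ potentials $(u,A)$, vanishing on $\Sigma_0$, such that the residual of $X+\mathcal T(u,A)$ is flat on every face. Their restriction to $Q$ depends linearly on $G$ on nearby cubes $Q'$, and
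$$\|(u,A)\|_{s+1,Q}\le C\max_{Q'}\|G\|_{s,Q'}.$$

*Proof.* First consider the faces perpendicular to $e_1$. With $A_1=0$, the equation $\operatorname{curl}A-\nabla u-\omega A=-G$ reads
$$\partial_1u=\partial_2A_3-\partial_3A_2+G_1,\quad \partial_1A_2=\partial_3u+\omega A_3-G_3,\quad \partial_1A_3=-\partial_2u-\omega A_2+G_2.$$
Prescribe $(u,A)=0$ on these faces. The equations determine the $j$-th normal derivatives, for $j<s+1$, as $C^{s+1-j}$ functions on the faces. By Taylor's theorem they form a Whitney jet of class $C^{s+1}$ along each plane. This jet vanishes wherever $G$ is flat.

Prescribe also the zero jet on $\Sigma_0$. If $x$ and $y$ lie on two faces and $|x-y|$ is small compared with their size, the faces have a common point within $C|x-y|$ of both. So the combined jet is Whitney compatible. Apply Whitney's bounded linear extension operator [22, Ch. VI], localized by a partition of unity.

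Repeat for $e_2$ and $e_3$, each time adding the faces already treated to $\Sigma_0$. ∎

The same proof works for a single plane and a compactly supported residual. The correcting potentials then vanish on the plane and can be supported in any fixed neighbourhood of the support.

Now let $Q^-,Q^+$ be adjacent cubes. Normalize their common square to have side $1$ and centre $0$ in the plane $x_3=0$, with $Q^+$ above it. A *packet* is a field with potentials in $C_c^{s+1}(B_{1/8})$ and residual flat on this plane. By (2), a packet $M$ satisfies $[M,Y]_{Q^-}=-[M,Y]_{Q^+}$ for every field $Y$ on the union. Packets on different faces of a grid have disjoint supports.

**Lemma 4.2.** Fix $l>0$. Let $\delta$ be small in terms of $l$, and $|\omega|$ small in terms of $l,\delta$. Put $N=\lfloor\delta^{-1/2}\rfloor$. Let $\mathcal Y$ be a space of $L^2$ fields on $Q^+$ of dimension at most $N$.

(a) There is a linear map $\xi\mapsto M(\xi)=\mathcal T(u,A)$ from $\mathbb R^N$ to packets with
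$$\|(u,A)\|_{C^{s+1}}\le C_l\delta^{-s}|\xi|,\qquad \|F_M\|_{Q^+}\ge c_l\delta^{3/2}|\xi|,\qquad \|G_M\|_{C^s(\{x_3\ge-\delta/2\})}\le\delta^l|\xi|.$$
For $Y\in\mathcal Y$ we have $F_M\perp F_Y$ in $L^2(Q^+)$, and $[M(\xi),Y]_{Q^+}=[M(\xi),M(\xi')]_{Q^+}=0$.

(b) For every antisymmetric form $\Phi$ on $\mathbb R^N$ of norm at most $\eta$, there is a linear map $M'$ into packets with
$$\|M'(\xi)\|_{C^s}\le\delta^{-2s}\eta^{1/2}|\xi|,\qquad [M'(\xi),M'(\xi')]_{Q^+}=\Phi(\xi,\xi'),\qquad [M'(\xi),Y]_{Q^+}=0\quad(Y\in\mathcal Y).$$
The potentials of $M'$ obey the same bound in $C^{s+1}$.

*Proof.* (a) Take a large integer $k$ and a smooth function $f$ equal to $\partial_3^k|x|^{-1}$ for $|x|\ge1/4$. Choose $10N$ points $y_j\in B_{1/32}\cap\{x_3=-\delta\}$ at mutual distances at least $\delta^{1/2}$. Take $\zeta\in C_c^\infty(B_{1/10})$ equal to $1$ on $B_{1/16}$, and put
$$f_j(x)=\delta^2\zeta(x)f((x-y_j)/\delta),\qquad M_j=\mathcal T(\partial_3f_j,\nabla f_j\times e_3).$$
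The residual of $M_j$ is $-e_3\Delta f_j-\omega\nabla f_j\times e_3$. For small $\omega$, its $C^s$ norm on $\{x_3\ge-\delta/2\}$ is $O(\delta^k)$. Flattening it on $x_3=0$ changes the potentials by $O(\delta^k)$.

On $B(y_j+2\delta e_3,\delta/2)$, the first component of $M_j$ has $L^2$ norm comparable to $\delta^{3/2}$. Every other $M_i$ is $O(\delta^{k/2})$ there. For large $k$, the three estimates therefore hold for $\sum\xi_jM_j$ with $\xi\in\mathbb R^{10N}$.

Now choose $N$ orthonormal coefficient vectors successively. At each step the required orthogonality relations impose at most $4N$ linear conditions.

(b) Let $\zeta(x_3)$ be a cutoff equal to $1$ near $0$. For test functions $g,a$ on the plane, consider $\mathcal T(g\zeta,a\zeta e_2)$. By (2), the form of two such fields is
$$\int(g'\partial_1a-g\,\partial_1a').$$
Flattening does not change any pairing, since its potentials vanish on $\partial Q^+$.

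Take the span of $3N$ disjoint translates of a function $\partial_1a$, where $a$ is a bump at scale $\delta$. Impose the $2N$ conditions that $\mathcal T(\zeta\partial_1a,0)$ and $\mathcal T(0,a\zeta e_2)$ pair to zero with $\mathcal Y$. Let $\iota$ be an $L^2$ isometry of $\mathbb R^N$ into the resulting subspace. Write $\Phi(\xi,\xi')=T\xi\cdot\xi'$. Take $g=\eta^{1/2}\iota\xi$ and $\partial_1a=\frac12\eta^{-1/2}\iota T\xi$, and flatten. ∎

For a field on a grid, put
$$p_Q^L(X)=\Big(\sum_{Q'\text{ within $L$ steps of }Q}\|F\|_{Q'}^2\Big)^{1/2}.$$
A family of bilinear forms indexed by the cubes is a *flow of size $\eta$ and range $L$* if its value at $Q$ is a sum $\sum_{Q'}\Phi_{QQ'}$ over adjacent cubes, where the $\Phi_{QQ'}$ are bilinear and
$$\Phi_{Q'Q}=-\Phi_{QQ'},\qquad |\Phi_{QQ'}(X,X')|\le\eta\,|Q|\,p_Q^L(X)\,p_Q^L(X').$$

We use the following observation. Suppose a bilinear density is a locally finite sum of terms of integral zero, each supported in one cube and the cubes touching it. Then its integrals over the cubes are sums $\sum_{Q'}\Phi_{QQ'}$ with $\Phi_{Q'Q}=-\Phi_{QQ'}$, where $\Phi_{QQ'}$ is bounded by the total $L^1$ norm of the nearby terms. To see this, move the integrals of each term along short paths to one cube.

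**Proposition 4.3.** For each $L$ there is $n$ such that the following holds when $\delta$ is small and $|\omega|$ is small in terms of $\delta$. Let $\mathcal X$ be a space of $C^s$ fields on a grid whose cubes have side at most $1$. Assume that on every cube $Q$:

1. $\dim\mathcal X|_Q\le\delta^{-1/3}$.
2. $\|X\|_{s,Q}\le\delta^{-s-2}\|F\|_Q+\delta^np_Q^L(X)$.
3. $\|G\|_{s,Q}\le\delta^np_Q^L(X)$, and $G$ is flat on $\Sigma_0$.
4. The forms $[\cdot,\cdot]_Q$ are a flow of size $\delta^n$ and range $L$.

Then there is a linear correction $X\mapsto X+\mathcal T(u,A)$ whose image is $\delta^{-s-3}$-admissible on every cube. The potentials vanish on $\Sigma_0$, and $\|(u,A)\|_{s+1,Q}\le C_\delta\, p_Q^{L'}(X)$ for some $L'=L'(L)$.

*Proof.* *Flatness and reciprocity.* Apply Lemma 4.1. Split its potentials by a partition of unity, and use (2) and the observation above. The reciprocity forms of the corrected fields are then a flow of size $C\delta^{n-s-2}$ and bounded range, measured in terms of the original fields.

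We may take each $\Phi_{QQ'}$ antisymmetric in $(X,X')$. It factors through a space of dimension $O(\delta^{-1/3})$. Cancel it using Lemma 4.2(b), with $\mathcal Y$ the corrected fields on $Q^+$.

We obtain a linear correction $Y$ such that the fields $X+Y$ have flat residuals on all faces and zero reciprocity forms. If $n\ge20s$, then
$$\|Y\|_{s,Q}\le\delta^{n/3}p_Q^{L_1}(X), \tag{7}$$
where $L_1\ge L$ depends only on $L$.

*Passing information.* Choose $l=(s+3)(b+2)$. Starting from $X^0=X$, perform $L_1$ rounds. In round $j+1$, let $\xi_Q$ be the coordinates of $F^j|_Q$ in an orthonormal basis of the space of these restrictions. Across each face of each $Q$, add the packet $M(\delta^l\xi_Q)$ from Lemma 4.2(a), with $Q^-=Q$. The result is $X^{j+1}$.

Choose the packets one at a time. Each time, let $\mathcal Y$ be spanned by the restrictions to $Q^+$ of all fields used so far, including the corrections $Y$. These spaces have dimension $O(\delta^{-1/3})$. The reciprocity forms of $X^j+Y$ remain zero, and the residuals remain flat.

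Put $a_Q^j=\|F^j\|_Q$. The packets received by $Q$ have first components orthogonal to $F^j$ and to each other. The packets sent by $Q$ have $C^s$ norm at most $C\delta^{l-s}a_Q^j$. Hence, for adjacent $Q,Q'$,
$$a_Q^{j+1}\ge\tfrac12a_Q^j,\qquad a_Q^{j+1}\ge\delta^{l+2}a_{Q'}^j.$$
The same orthogonality and Lemma 4.2(a) give
$$\|X^{j+1}-X^j\|_{s,Q}\le C\delta^{-s-3/2}a_Q^{j+1},\qquad \|G^{j+1}-G^j\|_{s,Q}\le C\delta^{l-s}a_Q^{j+1}.$$
After the last round,
$$a_Q^{L_1}\ge c\,\delta^{(l+2)L_1}p_Q^{L_1}(X).$$

Require also $n/3\ge(l+2)L_1+l$. Then (7) and the terms $\delta^np_Q^L$ in hypotheses 2 and 3 are $O(\delta^la_Q^{L_1})$. So $X^{L_1}+Y$ has $C^s$ norm at most $C\delta^{-s-2}$, and residual at most $C\delta^{l-s}$, relative to the norm of its first component on $Q$. This gives admissibility for small $\delta$. ∎

## 5. Exact realization on a cube

Let $1/r$ be a large odd integer, and divide the unit cube $Q$ into cubes of side $r$. Call the central cube the *hole*. The other cubes that touch the hole or $\partial Q$ are the *cells*. The remainder is the *core*. The cells have an inner and an outer component. Each cell is within two steps of a cell sharing a face with the core.

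**Lemma 5.1.** For each small $\delta$ there are $r<1/100$, $K$ and $\omega_0>0$ with the following property. Let $|\omega|\le\omega_0$, and let $\mathcal X$ be $R$-admissible on $Q$, where
$$R_*\le R\le\delta^{-s-3},\qquad \dim\mathcal X\le\delta^{-1/3}.$$
Then there are a function $\gamma$ with values in $[1/2,K]$ and a linear choice of replacements for the elements of $\mathcal X$ such that the replacements:

- are $\gamma$-fields in the core;
- vanish in the hole;
- form a $\delta^{-s-3}$-admissible space on each cell.

*Proof.* Let $n$ be given by Proposition 4.3 for $L=2$. Take $r\asymp\delta^{n'}$, with $n'$ so large that each factor $C\delta^{-C'}$ below is at most $r^{-1/2}$ for small $\delta$. The exponents $C'$ depend only on $q,b,s,n$. Then choose $l$ with $\delta^l\le r^s$. Estimates are stated for $\|F\|_Q=1$.

*Step 1: packets from the core.* Let $\xi$ be the coordinates of $F$ in an orthonormal basis. For each cell sharing a face with the core, place the packet $M(r^{q+2}\xi)$ on one such face. Here $Q^+$ is the cell and $\mathcal Y=\mathcal X|_{Q^+}$. Let $X^\sharp=\mathcal T(u^\sharp,A^\sharp)$ be the sum of these packets.

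Put $\tau=\delta r/4$. Let $Q'$ and $Q''$ be the concentric cubes of sides $1-2r-2\tau$ and $3r+2\tau$. Define
$$X_1=X+X^\sharp\ \text{ on }Q\setminus Q',\qquad X_1=X^\sharp\ \text{ on }Q''.$$
On these sets the residual of $X_1$ has $C^s$ norm $O(r^s)$ at scale $r$. This follows from flatness of $G$ on $\partial Q$ and from the choice of $l$.

*Step 2: a core with uniform bounds.* We claim that there are $K,\omega_0$, depending only on $\delta$, for which one can always find $\gamma\in[1/2,K]$, equal to $1$ outside $Q'\setminus Q''$, and $\gamma$-fields $X^\gamma$ on $Q$, linear in $X$, with
$$\|X^\gamma-X_1\|_{L^2((Q\setminus Q')\cup Q'')}\le r^{s-2}. \tag{8}$$

Suppose not. Take counterexamples for $K=k$ with $|\omega_k|\le1/k$. Since $\delta$ and $r$ are fixed, their orthonormal bases and packet potentials are bounded in $C^s$. Along a subsequence they converge in $C^2$, and the values of $R$ converge. In the limit $F=\nabla u$, with $u(0)=0$ and $\Delta u=-\operatorname{div}G$.

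We verify the hypotheses of Lemma 3.1 with $\eta=r^{s-1}$. The two integral conditions follow from $G|_{\partial Q}=0$ and reciprocity. After enlarging the absolute constant $R_*$, flatness gives
$$|\Delta u|\le CR^{-b-1}(d+2r)^{s-1}\le R^{-b}d^q+\eta\quad\text{on }Q\setminus Q''.$$
Next,
$$\|u^\sharp\|_{C^2}+\|\Delta u^\sharp\|_\infty\le C\delta^{-s}r^{q+1}\le R^{-b}\tau^q.$$
Finally, $|\Delta u^\sharp|\le\eta$ except in the parts $\{x_3<-\delta/2\}$ of the packets, where $d\ge\tau$.

Lemma 3.1 gives one bounded $\gamma$ with error at most $R^br^{s-1}\le r^{s-3/2}$. By Lemma 2.1, this $\gamma$ gives (8) for all large $k$. This is a contradiction.

*Step 3: gluing.* Put $Y=X^\gamma-X_1$. We find small potentials for $Y$ near the cells.

On the outer shell, cut off $J_Y$ within distance $\tau/4$ of $Q'$. Its flux around $Q'$ is zero, because it extends to a divergence-free vector field on $Q$. So the divergence created by the cutoff has mean zero. It can be removed inside the cube obtained by moving each face of $Q'$ outward by $\tau/2$.

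This gives a divergence-free vector field on $Q$ of norm at most $C\tau^{-1}r^{s-2}$. Take a vector potential $A$ for it, and subtract a gradient so that $\operatorname{div}A=0$. On the remaining shell, which is simply connected, $F_Y-\omega A=\nabla u$. The Poincaré constant of this shell is at most $C/r$. On the convex set $Q''$, potentials are obtained directly.

In both regions $\|(u,A)\|_{L^2}\le C\delta^{-1}r^{s-4}$, and
$$\operatorname{curl}A-\nabla u-\omega A=-G_{X_1},\qquad \operatorname{div}A=0.$$
This system is elliptic. Apply interior Schauder estimates on balls of radius comparable to $\tau$. On the parts of the cells at distance at least $r/4$ from $\partial Q$, the $C^{s+1}$ norm of $(u,A)$ at scale $r$ is at most
$$C\delta^{-C'}\big(r^{-5/2}r^{s-4}+r^s\big)\le r^{s-7}.$$

Take a cutoff $\chi$ at scale $r$ that equals $1$ near the core and vanishes within distance $r/2$ of the hole and of $\partial Q$. Define $X_2$ to be $X^\gamma$ in the core, $X_1+\mathcal T(\chi u,\chi A)$ in the cells, and zero in the hole. This is a replacement of $X$. Its residual is flat on the boundary of the grid of cells. On each cell $P$,
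$$\|X_2-X_1\|_{s,P}+\|G_{X_2}\|_{s,P}\le r^{s-8}. \tag{9}$$

*Step 4: localization.* We check the four hypotheses of Proposition 4.3 for the fields $X_2$. Hypothesis 1 holds by linearity.

The orthogonality and lower bound in Lemma 4.2(a), together with (9), give
$$p_P^L(X_2)\ge r^{q+3}\qquad(L=2)$$
on every cell. Hence (9) gives hypothesis 3.

The top Hölder seminorm of $X$ at scale $r$ is at most $Rr^s$, so $\|X\|_{s,P}\le C(\|F\|_P+Rr^s)$. A packet received by $P$ satisfies $\|M\|_{s,P}\le C\delta^{-s-3/2}\|F_M\|_P$. Orthogonality and (9) now give hypothesis 2.

The reciprocity forms of the inner cells sum to zero. Indeed, on their union with the hole, $X_2$ is a replacement of $X^\gamma$. The forms of $Q$ and of the core also vanish, so the forms of the outer cells sum to zero as well. By (9), each cell form is at most $r^{s-8.5}|P|$. Summing along a spanning tree of each component gives a flow with $|\Phi_{PP'}|\le r^{s-11}|P|$. Since $s-11>2q+7$, hypothesis 4 follows.

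Apply Proposition 4.3 and extend its potentials by zero. ∎

**Proposition 5.2.** For each $R\ge R_*$ there are $K,\omega_0,r>0$ with the following property. Let $\mathcal X$ be $R$-admissible on a cube $Q$ of side $\ell$, with $|\omega|\ell\le\omega_0$. Then there is $\gamma:Q\to[1/2,K]$ such that every $X\in\mathcal X$ has a replacement that is a $\gamma$-field, vanishes on the concentric cube of side $r\ell$, and has norm at most $C_R\|X\|_Q$.

*Proof.* Rescale to $\ell=1$, and fix a small $\delta\le R^{-3}$. Apply Lemma 5.1 to $Q$, then to each cell, and so on. Dimensions do not increase and the rescaled frequency decreases. So the same $\delta,r,K,\omega_0$ serve at every stage.

After $j$ stages the remaining cells have total volume at most $(7r)^j$. The cores and holes therefore define $\gamma$ almost everywhere, with $\gamma=1$ in the holes. The replacements $X_j$ are eventually constant almost everywhere.

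It remains to bound them. Write $J_j=\gamma_jF_j+G_j$. On the finished part, $\gamma_j=\gamma$ and $G_j=0$. On the remaining cells, $\gamma_j=1$. Admissibility gives $\|G_j\|_Q\le\frac1{10}\|F_j\|_Q$. Since $X_j-X$ has $H_0^1$ potentials,
$$\Big|\int_Q(F_j-F)\cdot(J_j-J)\Big|\le C|\omega|\,\|J_j-J\|_Q^2.$$
After decreasing $\omega_0$ in terms of $K$, this yields $\|X_j\|_Q\le C_K\|X\|_Q$. The weak limit of $X_j$ is the required replacement. ∎

## 6. Attaining all boundary data

Let $\Omega=B_1$. Its Whitney cubes are the maximal dyadic cubes $Q\subset\Omega$ with $\operatorname{dist}(Q,\partial\Omega)\ge100\,\ell(Q)$.

**Proposition 6.1.** For every sufficiently large integer $m$ there are $K,\omega_0>0$ and a cube $D\subset\Omega$ with the following property. For each $|\omega|\le\omega_0$ there is $\gamma:\Omega\to[1/2,K]$ such that every $L^2$ $\gamma$-field vanishes on $D$. This remains true after any change of $\gamma$ on $D$ within $[1/2,K]$. When $\omega=0$, every harmonic polynomial of degree at most $m$ has the same Cauchy data on $\partial\Omega$ as a solution of $\operatorname{div}\gamma\nabla u=0$.

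*Proof.* Parameters are chosen in the order $m$, $h$, $\omega_0$. Constants $C$ may depend on $m$ but not on $h$.

*Step 1: a commuting projection.* Subdivide each Whitney cube into $h^{-3}$ equal *elements*, where $h$ is a small negative power of $2$. Take a partition of unity $\varphi_i$ by normalizing standard bumps supported in the $17/16$ dilates of the elements. Then $\varphi_i=1$ near the centre of element $i$. Near the segment joining the centres of face-adjacent elements $i,j$, only $\varphi_i$ and $\varphi_j$ are nonzero.

Near centre $i$ choose a smooth probability density $\mu_i$. Choose a basis $p_{i\alpha}$ of the polynomials of degree at most $m$ with $\int p\,\mu_i=0$. Choose smooth vector fields $Z_{i\alpha}$, supported near that centre and dual to the $\nabla p_{i\alpha}$.

For face-adjacent $i,j$, choose smooth $Z_{ij}=-Z_{ji}$ supported near their segment, with $\operatorname{div}Z_{ij}=\mu_i-\mu_j$. For other touching pairs, define $Z_{ij}$ by summing along a short chain. Put $Z_{ii}=0$. With $(\cdot,\cdot)$ the $L^2$ product, define
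$$\mathsf PF=\sum_{i,\alpha}(F,Z_{i\alpha})\nabla(\varphi_ip_{i\alpha})+\sum_{i,j}(F,Z_{ij})\varphi_i\nabla\varphi_j,$$
$$\mathsf P_0u=\sum_i\varphi_i\Big((u,\mu_i)+\sum_\alpha(\nabla u,Z_{i\alpha})p_{i\alpha}\Big).$$
Then $\mathsf P\nabla=\nabla\mathsf P_0$, and $\mathsf P_0$ is a projection fixing polynomials of degree at most $m$.

Also $\mathsf P^2=\mathsf P$. Indeed, put $p_i=\sum_\alpha(F,Z_{i\alpha})p_{i\alpha}$. Near the segment from $i$ to $j$,
$$\mathsf PF=\nabla\big(\varphi_ip_i+\varphi_j(p_j+(F,Z_{ij}))\big),$$
so $\mathsf PF$ has the same coefficients as $F$.

Let $\mathsf R_i,\mathsf S_i$ be the operators of §2 on a ball about element $i$, whose radius is a large fixed multiple of the element size. Set
$$\mathsf K=(1-\mathsf P_0)\sum_i\varphi_i(1-\mathsf P_0)\mathsf R_i(1-\mathsf P),\qquad \mathsf T=1-\mathsf P-\nabla\mathsf K,\qquad \mathsf L=\sum_i\varphi_i\mathsf T\mathsf S_i.$$
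Since $\mathsf R_i\nabla u-u$ is constant, $\mathsf K\nabla=1-\mathsf P_0$. Also $\mathsf K\mathsf P=0$ and $\mathsf P_0\mathsf K=0$. It follows that
$$\mathsf T\nabla=0,\qquad \mathsf P\mathsf T=\mathsf T\mathsf P=0,\qquad \mathsf T^2=\mathsf T,\qquad \mathsf L\operatorname{curl}=\mathsf T. \tag{10}$$

These operators and their adjoints preserve smoothness. They act only across an absolutely bounded number of elements. Up to similarity there are finitely many local configurations, independently of $h$. Thus $\mathsf P$ and $\mathsf T$ are bounded on $L^2$, while $\mathsf K$ and $\mathsf L$ gain a factor of the local element size. Equivalence of norms on the local finite-dimensional spaces is uniform after rescaling.

*Step 2: the family.* Let $\mathcal V$ consist of all $V=\mathsf P\tilde F$ for which $(\tilde F,\tilde J)$, with $\tilde J=\mathsf P^*V$, is an $L^2$ field on $\Omega$.

Every flux is attained by some $\tilde J$. To see this, take divergence-free $J_0,J_1\in L^2(\Omega)$. Solve for $u$ in the closed subspace $\mathsf P_0H^1(\Omega)$ so that
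$$V=\nabla u+\omega\mathsf P\mathsf SJ_1,\qquad (V-J_0,\nabla\mathsf P_0\psi)=0\quad(\psi\in H^1(\Omega)).$$
The function $\psi-\mathsf P_0\psi=\mathsf K\nabla\psi$ belongs to $H^1_0$, because it is in $H^1$ and its quotient by the distance to $\partial\Omega$ is in $L^2$. Hence $(\mathsf P^*V,\nabla\psi)=(J_0,\nabla\psi)$. For small $\omega$, the map $J_1\mapsto\mathsf P^*V$ is a contraction. At its fixed point take $\tilde F=\nabla u+\omega\mathsf SJ_1$.

For $V\in\mathcal V$ define
$$X=(\tilde F,\tilde J)+\mathcal T(-\mathsf K\tilde F,\mathsf L^*V).$$
By (10), its components depend only on $V$:
$$F=V+\omega W,\quad\text{where } W=\mathsf L\tilde J+\mathsf L^*V,\qquad J=\mathsf P^*V+\mathsf T^*V=V+\mathsf K^*\operatorname{div}V. \tag{11}$$
Their restrictions to a Whitney cube lie in a space of dimension at most $Ch^{-3}$.

We make one small adjustment so that $F$ controls $V$ locally. In each Whitney cube $Q$, choose a linear map $V|_Q\mapsto\beta_Q\in C_c^\infty(Q)$ with $\|\nabla\beta_Q\|_Q=\|V\|_Q$. Require $\nabla\beta_Q$ to be orthogonal to all possible restrictions of $V$ and $W$. A dimension count in a fixed large space of test functions allows this, with $C^{s+1}$ bounds depending only on $m,h$.

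Add $\omega\nabla\beta_Q$ to $F$. This changes no reciprocity form and ensures $|\omega|\|V\|_Q\le\|F\|_Q$. Consequently
$$\|V\|_Q\le\|F\|_Q+C|\omega|\sum_{Q'\cap Q\ne\emptyset}\|V\|_{Q'}\le C\sum_{Q'\cap Q\ne\emptyset}\|F\|_{Q'}.$$
Let $\mathcal X$ be the resulting space. All local norms of $V$ used below are bounded by $Cp_Q^L(X)$ for one absolute $L$. Write $p=p_Q^L(X)$.

*Step 3: interior estimates.* Rescale $Q$ to the unit cube centred at $0$. Call a function in the range of $\mathsf P_0$ *discrete harmonic* in a ball if its gradient is orthogonal to the gradients of all functions in that range supported in the ball. Harmonic polynomials of degree at most $m$ are discrete harmonic.

We have $\operatorname{curl}V=\omega(\tilde J-\operatorname{curl}\mathsf L\tilde J)$. Using $\mathsf R,\mathsf S$ on $B_{10}$, we obtain on $B_9$
$$V=\mathsf PV=\nabla\mathsf P_0\mathsf RV+\mathsf P\mathsf S\operatorname{curl}V.$$
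Moreover $(V,\nabla\mathsf P_0\psi)=0$ for compactly supported $\psi$. Subtract from $\mathsf P_0\mathsf RV$ its energy projection onto the discrete functions supported in $B_5$. This gives $u$, discrete harmonic in $B_5$, with
$$V=\nabla u+O_{m,h}(|\omega|p) \tag{12}$$
in every fixed $C^k$ norm on $B_5$.

Fix $x\in2Q$. Let $e(t)$ be the least root mean square of $\nabla(u-\pi)$ on $B(x,t)$, over harmonic polynomials $\pi$ of degree at most $m$. We claim that there are $\theta\in(0,1/4)$ and $C_0$, depending only on $m$, such that
$$e(\theta t)\le\theta^{m-1/2}e(t)\qquad(C_0h\le t\le1). \tag{13}$$

Fix $\theta$ and suppose that no $C_0$ works. Rescale, subtract minimizing polynomials and normalize. We obtain discrete harmonic $u_k$ on $B_1$, with mesh size tending to zero, mean zero and unit gradient norm, that violate (13). A weak limit $u_\infty$ is harmonic, because $\mathsf P_0\psi\to\psi$ locally in $H^1$ for smooth $\psi$.

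Put $v_k=u_k-\mathsf P_0u_\infty$, which tends to zero locally in $L^2$. Take a cutoff $\chi$ that falls from $1$ to $0$ inside an open spherical shell $\mathcal A\subset B_{3/4}\setminus B_{1/2}$. Testing with $\mathsf P_0(\chi v_k)$ gives
$$\|\nabla v_k\|^2_{L^2(B_{1/2})}\le C\|\nabla v_k\|^2_{L^2(\mathcal A)}+o(1),$$
with $C$ independent of $\mathcal A$. Averaging over arbitrarily many disjoint shells proves strong $H^1$ convergence in $B_{1/2}$. By Taylor's theorem, the quantity $e(\theta)$ for $u_\infty$ is at most $C\theta^m$. For small $\theta$ this is a contradiction, which proves (13).

Iteration gives $e(t)\le Ct^{m-1/2}p$ down to $t\asymp h$. Summing the differences of successive minimizing polynomials bounds their nonconstant coefficients by $Cp$. Equivalence of norms at scale $h$ now gives
$$\|\nabla u\|_{C^{m-1}(Q)}\le Cp,\qquad \|\mathsf K^*\Delta u\|_{s,Q}\le Ch^{m-s-1/2}p. \tag{14}$$

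Let $n$ be given by Proposition 4.3 for our absolute $L$. Take $m\ge10(n+s+3)+s$ and $\delta=h^{10}$. Hypothesis 1 of that proposition holds for small $h$. Hypothesis 3 follows from (11), (12) and (14) for small $\omega$. So does hypothesis 2, using the interpolation inequality
$$\|\nabla u\|_{s,Q}\le C\delta^{-s-3/2}\|\nabla u\|_Q+C\delta^{m-1-s}\|\nabla u\|_{C^{m-1}(Q)}.$$

*Step 4: reciprocity.* We may omit the $\beta_Q$. Put $U=\mathsf K^*\operatorname{div}V$. By (11), the reciprocity density is
$$(V\cdot U'-U\cdot V')+\omega(W\cdot J'-J\cdot W'). \tag{15}$$
We have $U\cdot V'=\sum_iU\cdot\mathsf P(\varphi_iV')$. Each term has integral zero, since $\mathsf K\mathsf P=0$. By (12) and (14), the first bracket in (15) gives a flow of size $Ch^{m-s-1/2}+O_{m,h}(|\omega|)$.

For the second bracket, write $\simeq$ when two densities differ by one that gives a flow of size $O_{m,h}(1)$. For any of our local operators $\mathsf M$ we have $\mathsf Mf\cdot g\simeq f\cdot\mathsf M^*g$, by splitting $f=\sum\varphi_if$.

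Since $\tilde J$ is a curl, (10) gives $\mathsf P\mathsf L\tilde J=0$ and $\mathsf T\mathsf L\tilde J=\mathsf L\tilde J$. Therefore
$$W\cdot J'=(\mathsf L\tilde J+\mathsf L^*V)\cdot(\mathsf P^*V'+\mathsf T^*V')\simeq\mathsf L\tilde J\cdot V'+V\cdot\mathsf L\tilde J'+\mathsf L^*V\cdot\operatorname{curl}\mathsf L^*V'.$$
The right side is symmetric in $V,V'$ up to $\simeq$. So the second part of (15) gives a flow of size $O_{m,h}(|\omega|)$. This proves hypothesis 4.

*Step 5: conclusion.* Apply Proposition 4.3 to $\mathcal X$. Then apply Proposition 5.2 on each Whitney cube, with the same $R=\delta^{-s-3}$. We obtain one function $\gamma:\Omega\to[1/2,K]$ and, for every $V\in\mathcal V$, a $\gamma$-field on $\Omega$. The local bounds and bounded overlap show that this field is in $L^2(\Omega)$. It vanishes on the central hole $D$ of a fixed Whitney cube.

Its current is $\tilde J+\operatorname{curl}A$, plus the contributions of the replacements, and $A/\operatorname{dist}(\cdot,\partial\Omega)\in L^2$. Cutting off $A$ near $\partial\Omega$ shows that $\operatorname{curl}A$ has zero flux. The contributions of the replacements are summable in $L^2$, and each has zero flux.

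By Step 2, every flux is therefore attained by a $\gamma$-field vanishing on $D$. These remain $\gamma$-fields if $\gamma$ is changed on $D$. By uniqueness in Lemma 2.1, they are all the $L^2$ $\gamma$-fields when $\omega_0$ is small.

Finally, let $\omega=0$ and let $\pi$ be a harmonic polynomial of degree at most $m$. Then $V=\nabla\pi$ lies in $\mathcal V$, and (11) gives $X=(\nabla\pi,\nabla\pi)$. The subsequent changes preserve the flux. By the same distance estimate their scalar potentials sum to an element of $H_0^1(\Omega)$, so they preserve the Dirichlet data too. ∎

## 7. Proofs of the theorems

**Proof of Theorem 1.** Fix one $m$ in Proposition 6.1, and first suppose $0<\omega\le\omega_0$. When $\varepsilon=\mu=\gamma$, the fields $F_\pm=E\pm iH$ satisfy
$$\operatorname{curl}F_\pm=\pm\omega\gamma F_\pm.$$
So their real and imaginary parts define $\gamma$-fields with parameters $\pm\omega$.

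Take the medium of Proposition 6.1 for $+\omega$. Choose a fixed ball of radius $a$ inside $D$. In that ball, replace the medium by a rescaled copy of the medium for $-a\omega$. Then $F_+$ vanishes in $D$, and $F_-$ vanishes in the corresponding smaller cube. Both $E$ and $H$ vanish in this smaller cube, whose size and position do not depend on $\omega$.

Extend $\gamma$ by $1$, and translate the centre of the smaller cube to the origin. The structure now lies in $B_2$. For general $\omega$ and $t$, perform this construction at frequency $\omega t/2$ and dilate by $t/2$. ∎

Nesting more copies shields a ball at any prescribed finite set of frequencies, with a single nondispersive medium and the same $K$.

**Proof of Theorem 2.** Take $\gamma$ from Theorem 1 with $ct=2\rho$, and put
$$a_\rho(E,\psi)=\int_{B_2}\big(\gamma^{-1}\operatorname{curl}E\cdot\operatorname{curl}\psi-\omega^2\gamma E\cdot\psi\big).$$
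Let $a_0$ be the vacuum form. We first show that $a_\rho$ is uniformly invertible on $H_0(\operatorname{curl};B_2)$ for small $\rho$.

By the Fredholm alternative for Maxwell's equations [23], it suffices to exclude a sequence of unit vectors $E_k$ with $\rho_k\to0$ and $a_{\rho_k}(E_k,\cdot)\to0$. The coefficients $\gamma_k$ are uniformly bounded above and below, and tend to $1$ almost everywhere. So any weak limit solves the vacuum problem and is zero.

Write $E_k=E_k^0+\nabla p_k$, with $p_k\in H_0^1$ and $\operatorname{div}E_k^0=0$. Divergence-free fields in $H_0(\operatorname{curl})$ embed compactly in $L^2$, so $E_k^0\to0$ in $L^2$. Testing with $\nabla\overline{p_k}$ gives $\nabla p_k\to0$. Testing with $\overline{E_k}$ then gives $\operatorname{curl}E_k\to0$, a contradiction.

Thus $\gamma$ has an impedance map $\Lambda_\rho$. Let $E_0,E_0'$ be vacuum solutions with boundary data of unit norm. Let $E$ be the solution for $\gamma$ with the data of $E_0$. Vacuum solutions are uniformly smooth near $0$, and $\gamma-1$ is supported in a set of volume $O(\rho^3)$. Hence $\|E-E_0\|_{H(\operatorname{curl})}\le C\rho^{3/2}$. Up to a constant factor, the bilinear form of $\Lambda_\rho-\Lambda_0$ is
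$$a_\rho(E,E_0')-a_0(E_0,E_0')=(a_\rho-a_0)(E,E_0')=O(\rho^3).$$

By Theorem 1, every solution in $B_2$ vanishes in $B_{2\rho}$. Now take any solution in $B_2\setminus\overline{B_\rho}$ that is square integrable away from the inner sphere. Subtract the solution in $B_2$ with the same tangential electric data, and call the difference $(E,H)$. Pair it with an arbitrary solution $(E',H')$ in $B_2$. Since $(E',H')$ vanishes in $B_{2\rho}$, Green's formula has no inner boundary term. Thus
$$\int_{\partial B_2}(E'\times H)\cdot\nu=\int_{\partial B_2}(E\times H')\cdot\nu=0.$$
The tangential trace of $E'$ is arbitrary, so $\nu\times H=0$.

This proves all three assertions for the isotropic shell $B_2\setminus\overline{B_\rho}$. Push the medium forward by the map used in [1],
$$y\longmapsto\frac{2(1-\rho)+|y|}{2-\rho}\,\frac y{|y|}.$$
It is bi-Lipschitz onto $B_2\setminus\overline{B_1}$ and fixes $\partial B_2$. It therefore preserves nonsingularity, Maxwell's equations and the outer Cauchy data [1, §2]. ∎

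**Proof of Theorem 3.** Apply Proposition 6.1 with $\omega=0$ and $m\ge N$, and extend $\gamma$ by $1$. Any ball in the hidden cube satisfies assertion 1.

Each harmonic polynomial of degree at most $N$ agrees outside $B_1$ with a solution. So the symmetric operator $\Lambda^\gamma-\Lambda^1$ vanishes on spherical harmonics of those degrees.

By the Dirichlet principle, $\Lambda^\gamma$ lies between the maps for an insulating and a grounded ball $B_1$. Separation of variables shows that, in degree $j\ge1$, both differ from $\Lambda^1$ by a relative amount $O(4^{-j})$. The norm estimate follows. ∎
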